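\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*), leftmargin=*}

\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\bK}{\mathbf K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Bose--Einstein Condensation for Lattice Bosons:\\
\Large The Hard Core Gas at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the hard core Bose gas on $\bbZ^d$, $d\ge3$, condenses in the
thermodynamic limit at every density $0<\rho<1$. This holds in the ground state
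and up to temperatures of order $(\rho(1-\rho))^{2/d}$. Reflection positivity had
given the case $\rho=\frac12$. For the Bose--Hubbard model we obtain
condensation at every noninteger density when the repulsion is strong, at every
density when it is weak, and for every repulsion when the density is small. The
proofs rest on a new infrared bound. It comes from the diamagnetic inequality,
applied to a current that carries particles between two independent copies of
the system.
\end{abstract}

\tableofcontents
\newpage

Balaban, Feldman, Kn\"orrer and Trubowitz set out to show that a gas of weakly
interacting bosons on $\bbZ^3$ breaks its $U(1)$ symmetry when it is cold enough
\cite{Ov}. In \cite{P1,P2} they follow a small field approximation through
finitely many renormalization group steps, until a potential well has formed.
The large fields and the flow inside the well are not treated there, and the
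coupling must be small throughout. The question behind that work is whether
interacting lattice bosons condense in the thermodynamic limit. We approach this
question by a method that needs no small parameter, but does need the interaction
to be on--site.

Let $d\ge3$, let $L\ge4$ be even, and set $X=(\bbZ/L\bbZ)^d$ and $V=L^d$. The
Bose--Hubbard Hamiltonian is
\[
H=-\sum_{(x,y)}a_x^*a_y+\frac U2\sum_x n_x(n_x-1),\qquad n_x=a_x^*a_x,
\qquad 0<U\le\infty
\]
where $(x,y)$ runs over ordered pairs of nearest neighbours. The case $U=\infty$
is the \emph{hard core gas}, in which all operators are compressed to the subspace
where every $n_x\le1$. An \emph{equilibrium state} $\ev{\,\cdot\,}$ at temperature
$T>0$ is a grand canonical Gibbs state, with any chemical potential $\mu$. At $T=0$
it is the ground state with any fixed number of particles, which is unique by the
Perron--Frobenius theorem. The density and the condensate density are
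\[
\rho_X=\ev{n_0},\qquad \rho^0_X=\frac1{V^2}\sum_{x,y\in X}\ev{a_x^*a_y}
\]
Let $\rho^0(U,T,\rho)$ be the infimum of $\liminf\rho_X^0$ over all sequences of
equilibrium states with the given $U$ and $T$ for which $L\to\infty$ and
$\rho_X\to\rho$. Thus $\rho^0>0$ is condensation in the sense of Penrose and
Onsager \cite{PO}. No symmetry breaking field is used.

\begin{theorem}[The hard core gas]\label{thmHC}
There are $\theta,\tau>0$, depending only on $d$, such that
\[
\rho^0(\infty,T,\rho)\ge\theta\,\rho(1-\rho)
\qquad\text{for all }\ 0<\rho<1\ \text{ and }\
0\le T\le\tau\big(\rho(1-\rho)\big)^{2/d}
\]
For $d=3$ one may take $\theta=\frac1{60}$.
\end{theorem}

The bound has the right order, because $\rho^0\le\rho(1-\rho)$ always holds for the
hard core gas. See \cite{Toth} for upper bounds. At small density the range of
temperatures has the same order as for the ideal gas. In spin language \cite{MM},
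the spin $\frac12$ XY model has long range order at low temperature in every
transverse field below saturation. See Remark \ref{remXY}.

\begin{theorem}[The Bose--Hubbard model]\label{thmBH}
There are $\theta,\tau,\rho_*>0$, depending only on $d$, such that the following
holds.
\begin{enumerate}
\item Let $m\ge0$ be an integer and $I\subset(0,1)$ be compact. There are
$U_0<\infty$ and $T_0>0$ such that $\rho^0(U,T,m+r)\ge\theta\,(m+1)\,r(1-r)$
for all $r\in I$, $U_0\le U\le\infty$ and $0\le T\le T_0$.
(If $U=\infty$, only $m=0$ occurs.)
\item If $0<\rho\le\rho_*$ and $0\le T\le\tau\rho^{2/d}$, then
$\rho^0(U,T,\rho)\ge\rho/2$ for all $0<U\le\infty$.
\item If $0<U\le\tau\rho$ and $0\le T\le\tau\rho$, then
$\rho^0(U,T,\rho)\ge2^{-d-1}\rho$.
\end{enumerate}
\end{theorem}

Part (a) exhibits the condensed phases that Fisher, Weichman, Grinstein and Fisher
\cite{FWGF} predicted between the Mott insulators. Parts (b) and (c) together give
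condensation at all densities for weak coupling. For on--site interactions and
nearest neighbour hopping, this is the goal of \cite{Ov}.

We also bound the Goldstone singularity. Put
$\hat a_k=V^{-1/2}\sum_xe^{-ik\cdot x}a_x$,
$\hat n(k)=\ev{\hat a_k^*\hat a_k}$ and $\eps(k)=2\sum_{j=1}^d(1-\cos k_j)$, so
that $\hat n(0)=V\rho_X^0$.

\begin{theorem}[The other modes]\label{thmIR}
Let $0<U\le\infty$ and $T>0$. Set $\Lambda=(4d+|\mu|+2U\rho_X)/T$, omitting the
term $2U\rho_X$ if $U=\infty$. Then, for all momenta $q\ne0$,
\[
\big(\hat n(0)-\Lambda\big)_+\,\big(\hat n(q)-\Lambda\big)_+\le
\frac{4T\rho_XV}{\eps(q)}
\]
\end{theorem}

So whenever there is a condensate at $T>0$ and bounded $\mu$, we have
$\hat n(q)=O(|q|^{-2})$ uniformly in $L$, and no other mode is macroscopically
occupied.

The closest earlier results concern the hard core gas at half filling. Dyson, Lieb
and Simon \cite{DLS} proved condensation there for $d\ge3$. Kennedy, Lieb and
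Shastry \cite{KLS} treated the ground state for $d\ge2$, and Aizenman, Lieb,
Seiringer, Solovej and Yngvason \cite{ALSSY} added a staggered potential. These
proofs use reflection positivity, which relies on particle--hole symmetry and is
not available when $\rho\ne\frac12$ or $U<\infty$. For classical XY models there
are proofs of order that avoid it \cite{FS,GS}. Two recent preprints prove
condensation for the continuum hard sphere gas at sufficiently small density
\cite{OA1} and spontaneous magnetization for the quantum Heisenberg ferromagnet
\cite{OA2}. The latter, for spin $\frac12$, is a hard core gas with an attraction
tuned to produce $SU(2)$ symmetry. We use neither result.

The proof has three steps.
\begin{itemize}[topsep=2pt, itemsep=2pt, parsep=0pt]
\item We take two independent copies of the gas. In a basis built from their sum
and difference, the Gibbs operator has nonnegative entries. The diamagnetic
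inequality in that basis bounds a quadratic expression in the two point function
of a \emph{single} copy (\S\ref{secPos}).
\item We convert this into a weighted $L^2$ bound on the momentum distribution
(\S\ref{secIR}).
\item We show that a distribution which obeys this bound and has low enough kinetic
energy must have an atom at $k=0$ (\S\ref{secWeak} and \S\ref{secStrong}).
\end{itemize}
Several ingredients are borrowed. Sum and difference variables for two copies go
back to Ginibre \cite{Gin}, and Katsura and Tasaki \cite{KT} exploited a similar
sign structure for spin one bosons. The diamagnetism of bosons is Simon's
\cite{Sim}. The second step is a variant of the Falk--Bruch inequality \cite{FB}
as used in \cite{DLS}. The third follows \cite{KLS} in playing an infrared bound
against the energy. The new point is the choice of the current in the first step.
Appendix \ref{appInt} contains the integrals we need, and Appendix \ref{appNot}
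lists the notation.

The paper does not treat $d=2$, or the interactions of positive range allowed in
\cite{Ov}, and it does not locate the critical chemical potential. At finite $U$ it
leaves open the intermediate couplings at densities above $\rho_*$, and also, at
fixed large $U$, the densities very near a positive integer.

Throughout, $C$ denotes constants that depend only on $d$, and $e$ denotes a unit
lattice vector. We set
\[
s(k)=\Big(\frac1d\sum_{j=1}^d\sin^2k_j\Big)^{1/2},\qquad
\xi(k)=\frac1d\sum_{j=1}^d\cos k_j,\qquad \cZ=\{0,\pi\}^d
\]
The zero set of $s$ is $\cZ$. Sums over $k$ run over the lattice dual to $X$, and
$dk$ is normalized Lebesgue measure on $(\mathbb R/2\pi\bbZ)^d$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two Copies of the System --- Positivity and Diamagnetism}\label{secPos}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we derive the inequality on which everything else is based. Unless
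we say otherwise, $U<\infty$ and $T=1/\beta>0$ from now on. The cases $U=\infty$
and $T=0$ will be obtained as limits.

Let $N=\sum_xn_x$ and $K=H-\mu N$. The eigenspaces of $N$ are finite dimensional,
and $K$ grows quadratically with $N$ at fixed $V$. So all traces below converge and
may be differentiated term by term. The Gibbs state is invariant under the
symmetries of $X$. In the occupation number basis $e^{-\beta K}$ has nonnegative
entries, so operators with nonnegative entries have nonnegative expectations. In
particular
\[
\gamma=\ev{a_0^*a_e}
\]
is independent of $e$ and obeys $0\le\gamma\le\rho_X$.

On the tensor product of two Fock spaces we write $a_x$ and $b_x$ for the
annihilation operators of the two factors, and $\bK=K\otimes1+1\otimes K$. The
Gibbs state of $\bK$ is the product state and is again denoted by $\ev{\,\cdot\,}$.
Define two further independent families of boson operators $u_x,v_x$ by
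\[
a_x=\tfrac1{\sqrt2}(u_x+iv_x),\qquad b_x=\tfrac1{\sqrt2}(u_x-iv_x)
\]
We call the occupation number basis of the $u_x$ and $v_x$ the \emph{rotated basis}.
Substitution gives
\begin{align}
a_x^*a_y+b_x^*b_y&=u_x^*u_y+v_x^*v_y, \qquad
a_x^*b_y+b_x^*a_y=u_x^*u_y-v_x^*v_y \label{eqQuad}\\
a_x^{*2}a_x^2+b_x^{*2}b_x^2&=\tfrac12(u_x^2-v_x^2)^*(u_x^2-v_x^2)
   +2\,u_x^*u_x\,v_x^*v_x \label{eqQuart}
\end{align}

\begin{lemma}[Positivity]\label{lemPos}
\
\begin{enumerate}
\item The off--diagonal entries of $\bK$ in the rotated basis are nonpositive.
\item For all $x,y\in X$ we have
$\ev{a_x^*a_y^*a_ya_x}\le\rho_X^2+\ev{a_x^*a_y}^2\le2\rho_X^2$.
\item The ground state energies $E(N)$ of $H$ with $N$ particles obey
$E(N+1)+E(N-1)>2E(N)$ for all $N\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eqQuad} and \eqref{eqQuart}, the off--diagonal part of $\bK$ is
\begin{equation}\label{eqOff}
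-\sum_{(x,y)}(u_x^*u_y+v_x^*v_y)-\frac U4\sum_x(u_x^{*2}v_x^2+v_x^{*2}u_x^2)
\end{equation}

(b) By (a), $e^{-\beta\bK}$ has nonnegative entries in the rotated basis. Each copy
conserves its particle number, so
\[
0\le\ev{u_x^*u_y^*v_yv_x}
=\tfrac12\big\{\rho_X^2+\ev{a_x^*a_y}^2-\ev{a_x^*a_y^*a_ya_x}\big\}
\]

(c) We argue as in \cite{LM}. Consider the subspace with $2N$ particles in total
and an even number of $v$ particles. It consists of the $2N$ particle vectors that
are symmetric under exchange of the copies. The operator \eqref{eqOff} is
irreducible on it, so $\bK$ has a unique ground state $\Psi$ there, with strictly
positive components. By uniqueness, $\Psi$ is an eigenvector of $(N_a-N_b)^2$,
where $N_a,N_b$ are the particle numbers of the two copies. The eigenvalue is zero,
because $\Psi$ is not orthogonal to
$(a_0^*b_0^*)^N|0\rangle=2^{-N}(u_0^{*2}+v_0^{*2})^N|0\rangle$. So $\Psi$ is the
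product of two $N$ particle ground states. The symmetrized product of the $N+1$ and
$N-1$ particle ground states lies in the same subspace, and therefore has strictly
larger energy.
\end{proof}

\begin{definition}[Duhamel norm]\label{defDuh}
Choose an orthonormal eigenbasis of $K$, with energies $E_i$ and Gibbs weights
$p_i$. Label the product basis by $I,J$, with energies $E_I$ and weights $p_I$.
For an operator $O$ of the doubled system, set
\[
[O]=\int_0^\beta\ev{e^{t\bK}O^*e^{-t\bK}O}\,dt
=\sum_{I,J}|O_{IJ}|^2\,\frac{p_J-p_I}{E_I-E_J}
\]
The quotient is read as $\beta p_I$ when $E_I=E_J$. It is always at least
$\beta\min\{p_I,p_J\}$. Set
\[
B(k,k')=[\hat a_k^*\hat b_{k'}]
\]
\end{definition}

Since $[O^*]=[O]$ and the copies may be exchanged, $B(k,k')=B(k',k)$.

\begin{proposition}[Diamagnetic bound]\label{propDia}
\
\begin{enumerate}
\item $\displaystyle\frac1V\sum_ks(k)^2B(k,k)\le\frac\gamma2$.
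\item $B(q,0)\le\gamma V/\eps(q)$ for all $q\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_{xy}=-A_{yx}$ be a real function on pairs of nearest neighbours. Obtain
$\bK(A)$ from $\bK$ by replacing the hopping term with
\[
-\sum_{(x,y)}\big(e^{iA_{xy}}u_x^*u_y+e^{-iA_{xy}}v_x^*v_y\big)
\]
In the rotated basis this leaves the diagonal unchanged and multiplies the
off--diagonal entries by phases. By Lemma \ref{lemPos}.a and the Lie product
formula, the entries of $e^{-\beta\bK(A)}$ are bounded in modulus by those of
$e^{-\beta\bK}$. So $t\mapsto\Tr e^{-\beta\bK(tA)}$ has a maximum at $t=0$.

By \eqref{eqQuad}, $\bK(tA)=\bK+t\,\mathcal J+\frac12t^2\,\mathcal W+O(t^3)$ with
\[
\mathcal J=-i\sum_{(x,y)}A_{xy}(a_x^*b_y+b_x^*a_y),\qquad
\mathcal W=\sum_{(x,y)}A_{xy}^2(a_x^*a_y+b_x^*b_y)
\]
The second derivative at the maximum is nonpositive, which says that
$[\mathcal J]\le\ev{\mathcal W}$. Write
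$\mathcal J=\sum_{k,k'}M_{kk'}(\hat a_k^*\hat b_{k'}+\hat b_k^*\hat a_{k'})$. Each
copy conserves its own particle number and momentum, so the monomials in this sum
are mutually orthogonal for the quadratic form $[\,\cdot\,]$. Hence
\begin{equation}\label{eqDia}
\sum_{k,k'}|M_{kk'}|^2B(k,k')\le\gamma\sum_{(x,y)}A_{xy}^2
\end{equation}

(a) Take $A_{x,x\pm e_j}=\pm1$ for one coordinate direction $e_j$, and $A=0$ in the
others. Then $M_{kk'}=2\sin k_j\,\delta_{kk'}$, and the right hand side of
\eqref{eqDia} is $2\gamma V$. Average over $j$.

(b) Take $A_{xy}=\cos(q\cdot x)-\cos(q\cdot y)$, and write
$\cos(q\cdot x)=\sum_k\alpha_ke^{ik\cdot x}$. Then
$|M_{k0}|=|M_{0k}|=\eps(k)|\alpha_k|$, and the right hand side of \eqref{eqDia} is
$2\gamma V\eps(q)\sum_k|\alpha_k|^2$. Keep only the terms with $k=0$ or $k'=0$, and
use $B(-q,0)=B(q,0)$.
\end{proof}

\begin{remark}
For one copy, the same argument bounds the current--current correlation. That is a
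four point function, and says little about $\hat n(k)$. The current $\mathcal J$ has
one leg in each copy, so its correlation is a product of two point functions. It
generates a mere change of phases only in the rotated basis, which is why Lemma
\ref{lemPos}.a is needed. A repulsion between different sites would add exchange
terms of the wrong sign to \eqref{eqOff}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two Copies of the System --- Infrared Bounds}\label{secIR}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now pass from the Duhamel norm to equal time correlations. The price is a double
commutator. For $a_x$ itself this grows with $U$, so we allow a comparison with an
operator that makes only some of the transitions made by $a_x$.

\begin{definition}\label{defTrial}
Let $\chi$ be the characteristic function of a set of nonnegative integers, and let
$c_x=\chi(n_x)a_x$. Set
\begin{gather}
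g(k)=\ev{\hat c_k^*\hat a_k},\qquad w=\ev{[c_0,c_0^*]}=\ev{[a_0,c_0^*]}\notag\\
D=\sum_x\ev{[c_0,[K,c_x^*]]}\,\ev{c_0^*c_x}+w\,\ev{c_0^*[K,c_0]}\label{eqD}
\end{gather}
\end{definition}

Only $x=0$ and its neighbours contribute to $D$. Since
$0\le\ev{c_x^*a_y}\le\ev{a_x^*a_y}$ and $\ev{c_0^*c_0}\le\rho_X$, we have
\begin{equation}\label{eqBasic}
\frac1V|g(k)|\le\rho_X^0,\qquad
\frac1V\sum_{k\in S}|g(k)|\le\Big(\frac{\rho_X}V\sum_{k\in S}\hat n(k)\Big)^{1/2}
\end{equation}
for every $k$ and every set $S$ of momenta.

\begin{remark}\label{remCancel}
Suppose that $\chi$ is the characteristic function of a single integer $m$. The
commutator of the on--site part of $K$ with $c_x^*$ is then $(Um-\mu)c_x^*$. It
contributes $(Um-\mu)w\ev{c_0^*c_0}$ to the first term of \eqref{eqD} and the
opposite amount to the second. So in this case $K$ may be replaced by its hopping
term in \eqref{eqD}.
\end{remark}

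\begin{proposition}[Infrared bound]\label{propIR}
There is a decomposition $g=f+h$ into real functions such that
\begin{enumerate}
\item $\displaystyle\frac1V\sum_ks(k)\,\big|f(k)\big(f(k)+w\big)\big|
\le\frac12\sqrt{\gamma D}$,
\item for every set $S$ of momenta that is disjoint from $\cZ$,
\[
\frac1V\sum_{k\in S}|h(k)|\le\rho_X^{1/2}
\Big(\frac{T\gamma}{2V}\sum_{k\in S}\frac1{s(k)^2}\Big)^{1/4}
\]
\end{enumerate}
If $c=a$, then $f,h\ge0$.
\end{proposition}

\begin{proof}
Fix $k$ and let $a_{ij},c_{ij}$ be the matrix elements of $\hat a_k,\hat c_k$ in the
basis of Definition \ref{defDuh}. Then $g(k)=\sum\overline{c_{ij}}a_{ij}p_j$ and
$g(k)+w=\ev{\hat a_k\hat c_k^*}=\sum\overline{c_{ij}}a_{ij}p_i$. Set
\[
h(k)=\sum_{i,j}\overline{c_{ij}}\,a_{ij}\min\{p_i,p_j\}
\]
and $f=g-h$, so that
\begin{equation}\label{eqF}
f(k)=\sum_{i,j}\overline{c_{ij}}\,a_{ij}(p_j-p_i)_+,\qquad
f(k)+w=\sum_{i',j'}\overline{c_{i'j'}}\,a_{i'j'}(p_{i'}-p_{j'})_+
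\end{equation}
These sums do not depend on the choice of eigenbasis. They are real, because
complex conjugation composed with $x\mapsto-x$ is an antiunitary map that commutes
with $K$, $\hat a_k$ and $\hat c_k$.

(a) Let $O=\hat a_k^*\otimes\hat a_k=\hat a_k^*\hat b_k$ and
$Q=\hat c_k^*\otimes\hat c_k$. For $I=(j',i)$ and $J=(i',j)$,
\[
|O_{IJ}|=|a_{i'j'}a_{ij}|,\qquad |Q_{IJ}|=|c_{i'j'}c_{ij}|,\qquad
(p_j-p_i)_+(p_{i'}-p_{j'})_+\le(p_J-p_I)_+
\]
Multiply the two sums in \eqref{eqF} and apply the Schwarz inequality. This gives
\[
\big|f(k)(f(k)+w)\big|^2\le
\sum_{p_J>p_I}|O_{IJ}|^2\frac{p_J-p_I}{E_I-E_J}\ 
\sum_{p_J>p_I}|Q_{IJ}|^2(p_J-p_I)(E_I-E_J)
\]
Exchanging the copies maps $O$ to $O^*$ and $Q$ to $Q^*$. So each of these two sums
equals the corresponding sum over $p_J<p_I$. The first is therefore at most
$\frac12B(k,k)$, and the second equals
\[
D_k=\tfrac12\ev{[Q^*,[\bK,Q]]}=\ev{Q^*[\bK,Q]}
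\]
In the product state,
\begin{align*}
D_k&=\ev{\hat c_k[K,\hat c_k^*]}\ev{\hat c_k^*\hat c_k}
+\ev{\hat c_k\hat c_k^*}\ev{\hat c_k^*[K,\hat c_k]}\\
&=\ev{[\hat c_k,[K,\hat c_k^*]]}\ev{\hat c_k^*\hat c_k}
+w\ev{\hat c_k^*[K,\hat c_k]}
\end{align*}
where we used $\ev{[K,\hat c_k^*\hat c_k]}=0$. By Parseval's identity,
$\frac1V\sum_kD_k=D$. So, by Proposition \ref{propDia}.a,
\[
\frac1V\sum_ks\,|f(f+w)|\le\frac1V\sum_ks(k)\sqrt{\tfrac12B(k,k)D_k}
\le\sqrt{\tfrac14\gamma D}
\]

(b) Let $h_a(k)=\sum|a_{ij}|^2\min\{p_i,p_j\}$. With $I,J$ as above,
$\min\{p_i,p_j\}\min\{p_{i'},p_{j'}\}\le\min\{p_I,p_J\}$. By Definition
\ref{defDuh}, it follows that for all $k,k'$
\begin{equation}\label{eqHH}
h_a(k)\,h_a(k')\le T\,B(k,k')
\end{equation}
Hence $\frac1V\sum_ks^2h_a^2\le\frac12T\gamma$. Also
$|h(k)|^2\le\ev{\hat c_k^*\hat c_k}\,h_a(k)$. Two applications of the Schwarz
inequality give the claim.
\end{proof}

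For the hard core gas, $a_x=S_x^-$ and $n_x=S^3_x+\frac12$ are spin $\frac12$
operators and $H_{\rm hc}=-\sum_{(x,y)}S_x^+S_y^-$. From
$[H_{\rm hc},S_x^+]=2S_x^3\sum_eS^+_{x+e}$ we get
\begin{equation}\label{eqSpin}
\begin{gathered}
[S_0^-,[H_{\rm hc},S_0^+]]=2\sum_eS_0^-S_e^+,\qquad
[S_0^-,[H_{\rm hc},S_e^+]]=-4S_0^3S_e^3\\
S_0^+[H_{\rm hc},S_0^-]=\sum_eS_0^+S_e^-
\end{gathered}
\end{equation}
The sums run over the $2d$ unit vectors.

\begin{remark}
It may help to keep in mind the simplest case. For the ground state of the hard core
gas, Proposition \ref{propIR}.a and \eqref{eqSpin} lead to
\[
\frac1V\sum_ks(k)\,\hat n(k)\big(\hat n(k)+1-2\rho_X\big)
\le\gamma\sqrt{2d\,\ev{n_0(1-n_e)}}
\]
Since $1/s$ is integrable, this limits the number of particles that can sit near
$k=0$ without sitting at $k=0$. The variational bound
$\gamma\ge\rho_X(1-\rho_X)$ will force more particles than that to be there.
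\end{remark}

\begin{proof}[Proof of Theorem \ref{thmIR}]
Take $c=a$, so that $\hat n=f+h_a$. If $p_j>p_i$, then
$p_j-p_i\le\beta p_j(E_i-E_j)$. So \eqref{eqF} and the Schwarz inequality give
\[
f(k)^2\le\hat n(k)\,\beta\,\ev{[\hat a_k,[K,\hat a_k^*]]}
\]
The double commutator has expectation $-2d\,\xi(k)-\mu+2U\rho_X\le T\Lambda$. Hence
$f\le\frac12(\hat n+\Lambda)$ and $h_a\ge\frac12(\hat n-\Lambda)_+$. Now use
\eqref{eqHH} and Proposition \ref{propDia}.b.

As $U\to\infty$ with $X,\mu,T$ fixed, $e^{-tK}$ converges to the hard core
semigroup for each $t>0$. By Fatou's lemma, Proposition \ref{propDia}.b holds for
the hard core gas too. The argument above then applies to it. This time the double
commutator is bounded by $4d+|\mu|$, by \eqref{eqSpin}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Condensation --- Weak Coupling and Low Density}\label{secWeak}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

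We first treat the two regimes that have a small parameter. In them the numerical
values of the constants do not matter. In this section we write $\rho$ for $\rho_X$.

\begin{lemma}[Weak coupling]\label{lemWeak}
$\rho\le2^d\rho_X^0+C\rho^{3/4}\big(U^{1/4}+T^{1/4}\big)$.
\end{lemma}

\begin{proof}
Take $c=a$. Then $g=\hat n$ and $w=1$. The quadratic part of $K$ cancels in
\eqref{eqD}, leaving
\[
D=U\big(2\rho^2-\ev{n_0(n_0-1)}\big)\le2U\rho^2
\]
In $\rho=\frac1V\sum_k\hat n(k)$, the points of $\cZ$ contribute at most
$2^d\rho_X^0$, by \eqref{eqBasic}. As $f\ge0$, Proposition \ref{propIR} and Lemma
\ref{lemInt}.a give
\[
\frac1V\sum_{k\notin\cZ}f\le\Big(\frac1V\sum_ksf^2\Big)^{1/2}
\Big(\frac1V\sum_{k\notin\cZ}\frac1s\Big)^{1/2}\le C(U\rho^3)^{1/4},\qquad
\frac1V\sum_{k\notin\cZ}h\le C(T\rho^3)^{1/4}\qedhere
\]
\end{proof}

\begin{lemma}[Low density]\label{lemLow}
There are $\rho_1,\tau_1>0$, depending only on $d$, such that the following holds
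for all $U$. If $\frac1V\le\rho\le\rho_1$ and $T\le\tau_1\rho^{2/d}$, then
$\rho^0_X\ge\rho/2$.
\end{lemma}

\begin{proof}
We may assume that $\rho_1\le\frac14$ and $\tau_1\le1$. Take $\chi=1_{\{0\}}$, so
that $c=|0\rangle\langle1|$ on each site and $0\le w\le1$.

\emph{Step 1: $D\le C\rho^2$.} We use Remark \ref{remCancel} and the one site
identities
\[
[c,a^*]=|0\rangle\langle0|-|1\rangle\langle1|=:\zeta,\qquad
[c,a]=\sqrt2\,|0\rangle\langle2|
\]
The double commutator in the term $x=0$ of \eqref{eqD} is a signed sum of boundedly
many operators, each of which lies entrywise between $0$ and some $a_0^*a_e$ or
$a_e^*a_0$. So that term is at most $C\gamma\rho$.

For $x=e$ the double commutator is $-\zeta_0\zeta_e$, minus an operator with
nonnegative entries. Also $\zeta_0\zeta_e\ge1-2n_0-2n_e$. So the term $x=e$ is at
most $-(1-4\rho)\ev{c_0^*c_e}$. The last term of \eqref{eqD} is
\[
w\sum_e\big\langle c_0^*a_e+\sqrt2\,(|1\rangle\langle2|)_0\,a_e^*\big\rangle
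\le2d\gamma
\]
Hence $D\le C\rho^2+2d(\gamma-\ev{c_0^*c_e})$. Put $a'=a-c$. Then
$a'^*a'\le n(n-1)$ and $a'=1_{n\ge1}\,a'$. By the Schwarz inequality and Lemma
\ref{lemPos}.b,
\[
\gamma-\ev{c_0^*c_e}\le2\ev{a_0'^*a_e}
\le2\ev{n_0(n_0-1)}^{1/2}\ev{n_0n_e}^{1/2}\le4\rho^2
\]

\emph{Step 2: the kinetic energy $\mathcal K=\frac1V\sum_k\eps(k)\hat n(k)$ is at
most $C\rho(\rho+T)$.} Compare the Gibbs state with the product of the one site
vectors $\sqrt{1-\rho}\,|0\rangle+\sqrt\rho\,|1\rangle$, which has the same density
and no interaction energy. The Gibbs variational principle gives
$\mathcal K\le2d\rho^2+T\mathcal S/V$, where $\mathcal S$ is the entropy. The
relative entropy with respect to the state proportional to
$\exp\{-\sum_k(1+\frac{\eps(k)}{2T})\hat a_k^*\hat a_k\}$ is nonnegative, so
\[
\frac{\mathcal S}V\le\rho+\frac{\mathcal K}{2T}
-\frac1V\sum_k\log\big(1-e^{-1-\eps(k)/2T}\big)
\le\rho+\frac{\mathcal K}{2T}+C\Big(T^{d/2}+\frac1V\Big)
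\]
The last term is at most $C\rho$, and Step 2 follows.

\emph{Step 3.} By Lemma \ref{lemPos}.b,
$\frac1V\sum_kg(k)=\ev{1_{n_0=1}}\ge\rho-2\rho^2$. Let $0<\kappa\le1$. By
\eqref{eqBasic} and Step 2, the point $k=0$ contributes at most $\rho_X^0$ to this
sum, and the region $|k|\ge\kappa$ at most $C\rho\sqrt{\rho+T}/\kappa$. In the
remaining region we use $|f|\le1+|f(f+w)|^{1/2}$. Proposition \ref{propIR}, Step 1
and Lemma \ref{lemInt}.a give
\[
\frac1V\sum_{0<|k|<\kappa}|g(k)|\le C\kappa^d+C\big(\rho^{3/2}\kappa^{d-1}\big)^{1/2}
+C\rho^{1/2}\big(T\rho\,\kappa^{d-2}\big)^{1/4}
\]
With $\kappa=\eta\rho^{1/d}$ and $0<\eta\le1$, we obtain
\[
\frac{\rho_X^0}\rho\ge1-2\rho-C\Big\{\eta^d+\rho^{\frac14-\frac1{2d}}+\tau_1^{1/4}
+\frac1\eta\big(\rho^{1-\frac2d}+\tau_1\big)^{1/2}\Big\}
\]
Choose $\eta$ small, and then $\rho_1$ and $\tau_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Condensation --- Strong Coupling and Conclusion of the Proof}\label{secStrong}
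%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

At strong coupling and general density there is no small parameter, and we have to
keep track of numbers. Fix an integer $m\ge0$ and $0<r<1$, and set
$\sigma=r(1-r)$. Consider any sequence of grand canonical states, each with
$U<\infty$ and $T>0$, along which
\begin{equation}\label{eqSeq}
L\to\infty,\qquad U\to\infty,\qquad T\to0,\qquad\rho_X\to m+r
\end{equation}
No relation between these limits is assumed.

\begin{proposition}\label{propStrong}
There is a $\theta_1>0$, depending only on $d$, such that
$\liminf\rho_X^0\ge\theta_1(m+1)\sigma$ along every sequence \eqref{eqSeq}.
For $d=3$ one may take $\theta_1=\frac1{54}$.
\end{proposition}

We prepare the proof with two lemmas. Let $\Pi_x$ be the projection onto
$n_x\in\{m,m+1\}$, and identify its range with a spin $\frac12$. Take
$\chi=1_{\{m\}}$, so that
\[
c_x=\Pi_xa_x\Pi_x=\sqrt{m+1}\,S_x^-
\]
Pass to a subsequence along which $\rho_X^0/(m+1)$ tends to its lower limit, which
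we call $\nu_0$, and along which the expectations of all finite products of spin
operators converge.

\begin{lemma}[The limiting spin state]\label{lemLimit}
The limits define a state $\omega$ of the spin $\frac12$ system on $\bbZ^d$ that has
all the lattice symmetries and obeys $\omega(S_0^3)=r-\frac12$. Set
\[
\gamma_\infty=\omega(S_0^+S_e^-),\qquad\Delta=\tfrac14-\omega(S_0^3S_e^3)
\]
\begin{enumerate}
\item $\ev{c_x^*a_y}\to(m+1)\,\omega(S_x^+S_y^-)$ for all $x,y$, and
\[
w\to(m+1)(1-2r),\qquad
\tfrac12\sqrt{\gamma D}\to(m+1)^2\,\gamma_\infty\sqrt{2d\Delta}
\]
\item $\gamma_\infty\ge\sigma$ and $0\le\Delta\le\min\{r,1-r\}$.
\item If $d=3$, then $\gamma_\infty+\Delta\le\frac7{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_X=m+r_X$. Compare the Gibbs state with the product of the vectors
$\sqrt{1-r_X}\,|m\rangle+\sqrt{r_X}\,|m+1\rangle$, which has the same density. The
polynomials $n(n-1)$ and $(n-m)(n-m-1)$ differ by an affine function, and the
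entropy per site is bounded because the density is. So
\begin{equation}\label{eqVar}
\frac U2\ev{(n_0-m)(n_0-m-1)}-2d\gamma\le-2d(m+1)\,r_X(1-r_X)+O(T)
\end{equation}
The polynomial $(n-m)(n-m-1)$ vanishes at $m$ and $m+1$ and is at least $2$ at all
other integers. As $\gamma\le\rho_X$, it follows that $\ev{1-\Pi_0}\to0$ and that
$\ev{n_0^2}$ is bounded. So $\omega$ is a state with the stated properties.

(a) By Remark \ref{remCancel}, all of the quantities in question are built from
expectations of products of $c$'s and $c^*$'s with at most two factors $a$ or
$a^*$, these being at different sites. By the Schwarz inequality and the bound on
$\ev{n_0^2}$, such a product may be sandwiched between the projections $\Pi_x$ of
the sites involved, with an error that tends to zero. Since $c=\Pi c\Pi$, this
replaces every $a$ by $c$. Hence the first two limits hold,
$\gamma\to(m+1)\gamma_\infty$, and by \eqref{eqSpin}
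\[
\frac D{(m+1)^3}\to4d\,\gamma_\infty r-2d\,(1-4\Delta)\gamma_\infty
+2d\,(1-2r)\gamma_\infty=8d\,\gamma_\infty\Delta
\]

(b) The first bound follows from \eqref{eqVar}. The second holds because $\Delta$ is
the probability that the spin at $0$ is up and the spin at $e$ is down.

(c) This is Anderson's bound \cite{And}. We have
$\gamma_\infty+\Delta-\frac14=\omega(S_0^1S_e^1+S_0^2S_e^2-S_0^3S_e^3)$. Sum over
the six neighbours, and rotate the spin at $0$ by $\pi$ about the third axis. The
operator becomes $-\vec S_0\cdot\sum_e\vec S_e$. If the neighbours have total spin
$\ell\le3$, its eigenvalues are at most $\frac12(\ell+1)\le2$. So
$\gamma_\infty+\Delta-\frac14\le\frac13$.
\end{proof}

\begin{lemma}[Test functions]\label{lemTest}
Let $\bar r=\min\{r,1-r\}$ and $\delta=1-2\bar r$. There is a positive measure $\nu$
on $(\mathbb R/2\pi\bbZ)^d$, with $\int d\nu=\bar r$ and
$\int\xi\,d\nu=\gamma_\infty$, such that for every real continuous function $\phi$
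\begin{equation}\label{eqTest}
2\int\phi\,d\nu\le2\nu_0\sum_{k\in\cZ}\phi(k)_+
+\gamma_\infty\sqrt{2d\Delta}
+\int\frac{\big(\phi-\frac12\delta s\big)_+^2}{s}\,dk
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $r\le\frac12$. Consider the measures that give the mass
$\frac{g(k)}{(m+1)V}$ to each point $k$ of the dual lattice. Their total variations
are bounded, by \eqref{eqBasic}. By Lemma \ref{lemLimit}.a they converge weakly to
the measure $\nu$ with Fourier coefficients $\omega(S_0^+S_x^-)$. This measure is
positive and has the stated moments.

Let $F=\max\{\phi,\frac12\delta s\}$, which is nonnegative, and let
$\delta_X=\frac w{m+1}$. For $k\notin\cZ$ and real $t$, completing the square gives
\[
2Ft\le s\,t(t+\delta_X)+\frac{(F-\frac12\delta_Xs)^2}s
\]
Insert $t=\frac{f(k)}{m+1}$ and sum over $k\notin\cZ$, using Proposition
\ref{propIR}.a. For $k\in\cZ$ use \eqref{eqBasic}. The result is
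\[
\frac2V\sum_k\frac{F\,g}{m+1}\le\frac{2\rho^0_X}{m+1}\sum_{k\in\cZ}F(k)
+\frac{\sqrt{\gamma D}}{2(m+1)^2}
+\frac1V\sum_{k\notin\cZ}\frac{(F-\frac12\delta_Xs)^2}s
+\frac{2\|F\|_\infty}V\sum_{k\notin\cZ}|h|
\]
The last term is $O(T^{1/4})$, by Proposition \ref{propIR}.b and Lemma
\ref{lemInt}.a. The same lemma shows that the Riemann sum converges. Take the limit,
and use $\phi\le F$ and $\nu\ge0$.

If $r>\frac12$, apply the same argument with $g+w$, $f+w$ and $-w$ in place of $g$,
$f$ and $w$. This does not change $f(f+w)$, and it changes the first bound in
\eqref{eqBasic} by $O(1/V)$. The limit measure now has the Fourier coefficients
$\omega(S_0^-S_x^+)$, so it is again positive and has the stated moments.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propStrong}]
Lemma \ref{lemTest} and parts (b) and (c) of Lemma \ref{lemLimit} depend on $r$ only
through $\bar r$. So we write $r$ for $\bar r$ and assume that $r\le\frac12$. We have to show
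that $\nu_0\ge\theta_1\sigma$.

In \eqref{eqTest}, drop $\frac12\delta s$, use $\Delta\le r$, replace $\phi$ by
$\lambda\phi$, and optimize over $\lambda>0$. This gives
\begin{equation}\label{eqSimple}
\nu_0\sum_{k\in\cZ}\phi(k)_+\ge\int\phi\,d\nu
-\Big(\gamma_\infty\sqrt{2dr}\int\frac{\phi_+^2}s\,dk\Big)^{1/2}
\end{equation}

\emph{Case 1: $r\le\frac2{3d}$.} Take $\phi=\xi-1+3r$. On $\cZ\setminus\{0\}$ we
have $\xi\le1-\frac2d$, so the left hand side of \eqref{eqSimple} is $3r\nu_0$. Put
$t=\gamma_\infty/\sigma\ge1$. Since $\sigma\ge2r^2$,
\[
\int\phi\,d\nu=(t-1)\sigma+2r^2\ge2r^2t
\]
By Lemma \ref{lemInt}.d, the square root in \eqref{eqSimple} is at most
$1.8\,r^2\sqrt t$. So $3r\nu_0\ge0.2\,r^2$, and $\nu_0\ge r/15\ge\sigma/15$.

\emph{Case 2: $d\ge4$ and $\frac2{3d}\le r\le\frac12$.} Take $\phi=\xi$. By Lemma
\ref{lemInt}.b and $\gamma_\infty\ge\sigma$,
\[
2^d\nu_0\ge\gamma_\infty\Big\{1-\Big(\frac{0.4608}{d\,r(1-r)^2}\Big)^{1/4}\Big\}
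\]
The function $r(1-r)^2$ takes its minimum over our interval at an endpoint. So
\[
d\,r(1-r)^2\ge\min\big\{\tfrac23\big(\tfrac56\big)^2,\tfrac12\big\}
=\tfrac{25}{54}>0.4629
\]
and $\nu_0\ge2^{-d}\,10^{-3}\sigma$.

\emph{Case 3: $d=3$ and $\frac29\le r\le\frac12$.} Here $0\le\delta\le\frac59$ and
$\sigma=\frac14(1-\delta^2)$. Use \eqref{eqTest} with $\phi=\frac32\xi$, for which
$\sum_\cZ\phi_+=3$. The shift of $k$ by $(\pi,\pi,\pi)$ preserves $s$ and reverses
$\xi$. Also $\int s\,dk\le(\int s^2dk)^{1/2}=2^{-1/2}$. So, by Lemma
\ref{lemInt}.b,c,
\begin{align*}
\int\frac{(\phi-\frac12\delta s)_+^2}s\,dk
&\le\int_{\xi>0}\frac{(\phi-\frac12\delta s)^2}s\,dk
=\frac94\int\frac{\xi_+^2}s\,dk-\frac{3\delta}2\int\xi_+\,dk
+\frac{\delta^2}8\int s\,dk\\
&\le0.36-\tfrac3{16}\delta+0.09\,\delta^2
\end{align*}
Since $\sqrt{6\Delta}<3$ and $\gamma_\infty\ge\sigma$, we arrive at
\[
6\nu_0\ge\tfrac14(1-\delta^2)\big(3-\sqrt{6\Delta}\big)-0.36+\tfrac3{16}\delta
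-0.09\,\delta^2
\]
If $0\le\delta\le\frac13$, then Lemma \ref{lemLimit}.b,c gives
$\sqrt{6\Delta}\le(2+\frac32\delta^2)^{1/2}\le1.415+0.531\,\delta^2$, and
\[
6\nu_0\ge0.036+0.1875\,\delta-0.62\,\delta^2
\]
If $\frac13\le\delta\le\frac59$, then
$\sqrt{6\Delta}\le\sqrt{6r}=\sqrt{3-3\delta}\le\frac74-\delta$, and
\[
6\nu_0\ge-0.0475+0.4375\,\delta-0.4025\,\delta^2-0.25\,\delta^3
\]
Both polynomials are concave for $\delta\ge0$. At the endpoints of their intervals,
the first takes the values $0.036$ and $0.0296\ldots$, and the second takes the
values $0.0443\ldots$ and $0.0284\ldots$. So $6\nu_0\ge0.028>\frac1{36}$, and
$\nu_0\ge\frac1{216}\ge\frac\sigma{54}$.
\end{proof}

\subsubsection*{Completion of the Proofs of Theorems \ref{thmHC} and \ref{thmBH}}

\begin{proof}
On a fixed torus, every equilibrium state is a limit of grand canonical states with
$U<\infty$ and $T>0$, and $\rho_X$ and $\rho_X^0$ converge in this limit. Indeed, for
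$U<\infty$, Lemma \ref{lemPos}.c shows that the $N$ particle ground state is the
unique ground state of $K$ for a suitable $\mu$. So it is the limit $T\to0$ of Gibbs
states. The hard core states are the limits $U\to\infty$ at fixed $\mu$ and $T>0$,
or at fixed $N$ and $T=0$.

Parts (c) and (b) of Theorem \ref{thmBH} therefore follow from Lemmas
\ref{lemWeak} and \ref{lemLow}, with $\rho_*=\frac12\rho_1$ and $\tau$ small enough.

Let $\theta=\frac9{10}\min\{\theta_1,\frac12\}$, which is $\frac1{60}$ when $d=3$.
Suppose that part (a) fails. Then there are $U_j\to\infty$, $T_j\to0$ and
$r_j\to r\in I$ such that
\[
\rho^0(U_j,T_j,m+r_j)<\theta(m+1)\,r_j(1-r_j)
\]
Here $U_j=\infty$ and $T_j=0$ are allowed. For each $j$, choose an equilibrium state
with $L\ge j$ whose density and condensate density are within $\frac1j$ of $m+r_j$
and $\rho^0(U_j,T_j,m+r_j)$. Approximate it as in the first paragraph. This
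produces a sequence \eqref{eqSeq} with $\liminf\rho_X^0\le\theta(m+1)\sigma$, which
contradicts Proposition \ref{propStrong}.

For $\rho_*\le\rho\le1-\rho_*$, Theorem \ref{thmHC} is part (a) with $m=0$ and
$U=\infty$, after $\tau$ has been decreased. For $\rho\le\rho_*$ it follows from part
(b). The particle--hole transformation $S_x^\pm\mapsto S_x^\mp$ maps equilibrium
states of the hard core gas to equilibrium states. It replaces $\rho_X$ by
$1-\rho_X$ and changes $\rho_X^0$ by at most $\frac1V$. This covers
$\rho\ge1-\rho_*$.
\end{proof}

\begin{remark}\label{remXY}
For $U=\infty$, the operator $K$ is, up to a constant, the XY Hamiltonian
\[
-\sum_{(x,y)}(S_x^1S_y^1+S_x^2S_y^2)-\mu\sum_xS_x^3
\]
Its ground state is fully polarized when $|\mu|>2d$. Let $|\mu|<2d$. Product trial
states show that the free energy per site of $K$ is at most $-(2d+\mu)^2/(8d)$. It is
also at least $-(2d+\mu)\rho_X-T\log2$. So $\rho_X$ is bounded away from $0$ for
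small $T$, and by particle--hole symmetry it is bounded away from $1$. Theorem
\ref{thmHC} then gives long range order in the $(1,2)$ plane, at all sufficiently low
temperatures, for every $|\mu|<2d$.
\end{remark}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integrals over the Brillouin Zone}\label{appInt}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The only number that we take from the literature is Watson's integral \cite{Wat}
\[
W=\int\frac{dk}{1-\xi(k)}=1.51638\ldots\qquad(d=3)
\]

\begin{lemma}\label{lemInt}
Let $d\ge3$.
\begin{enumerate}
\item For $j=0,1,2$ and $\kappa>0$,
\[
\frac1V\sum_{0<\operatorname{dist}(k,\cZ)<\kappa}s(k)^{-j}\le C\kappa^{d-j}
\]
For continuous $F$, $\ \frac1V\sum_{k\notin\cZ}\frac Fs\to\int\frac Fs\,dk\ $ as
$L\to\infty$.
\item $\displaystyle\int\frac{\xi_+^2}s\,dk\le\frac{0.48}d$.
\item If $d=3$, then $\int\xi_+\,dk\ge\frac18$.
\item If $0<r\le\frac2{3d}$, then
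$\displaystyle(1-r)\sqrt{2dr}\int\frac{(\xi-1+3r)_+^2}s\,dk\le3.24\,r^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $L$ is even, $\cZ$ is contained in the dual lattice. Also $s(k)$ is
comparable to $\operatorname{dist}(k,\cZ)$. The bound follows by comparison with an
integral. For $j=1$ it controls the part of the Riemann sum near $\cZ$, uniformly in
$L$.

(b) Shifting one component of $k$ by $\pi$ preserves $s$ and reverses the
corresponding cosine. Also $\sum_j\cos^2k_j=d(1-s^2)$. So
\[
\int\frac{\xi_+^2}s\,dk=\frac12\int\frac{\xi^2}s\,dk
=\frac1{2d}\int\frac{1-s^2}s\,dk
\]
The function $t\mapsto(1-t)/\sqrt t$ is convex, and $s^2$ is the average, over all
triples of coordinates, of the three dimensional $s^2$. By Jensen's inequality it
suffices to bound the last integral by $0.96$ when $d=3$.

Since $s(k)^2=\frac12(1-\xi(2k))$, that integral equals
$2^{-1/2}\int(1+\xi)(1-\xi)^{-1/2}dk$. Expand the integrand in powers of $\xi$. The
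odd powers integrate to zero. The coefficients of $\xi^0,\xi^2,\xi^4,\ldots$ are
$1,\frac78,\frac{75}{128},\ldots$, and they decrease. We have
$\int\xi^2dk=\frac16$ and $\sum_{j\ge0}\int\xi^{2j}dk=W$. So the integral is at most
\[
\tfrac1{\sqrt2}\Big\{1+\tfrac7{48}+\tfrac{75}{128}\big(W-\tfrac76\big)\Big\}<0.956
\]

(c) We have $\int\xi^2dk=\frac16$ and $\int\xi^4dk=\frac5{72}$. By H\"older's
inequality,
\[
2\int\xi_+\,dk=\int|\xi|\,dk\ge\big(\tfrac16\big)^{3/2}\big(\tfrac5{72}\big)^{-1/2}
=\tfrac1{\sqrt{15}}>\tfrac14
\]

(d) The variables $t_j=1-\cos k_j$ are independent, each with density
$(\pi\sqrt{2t_j})^{-1}(1-\frac{t_j}2)^{-1/2}$. Put $t=\sum_jt_j$ and
$t_0=3dr\le2$, so that $\xi-1+3r=(t_0-t)/d$. For $t<t_0$,
\[
\prod_j\Big(1-\frac{t_j}2\Big)\ge1-\frac t2,\qquad
s^2\ge\frac{2t}d\Big(1-\frac t2\Big),\qquad
\frac{t_0-t}{1-t/2}\le t_0
\]
The $d$--fold convolution of $(\pi\sqrt{2t})^{-1}$ is
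$(2\pi)^{-d/2}\,t^{d/2-1}/\Gamma(\frac d2)$. Hence
\[
\int\frac{(\xi-1+3r)_+^2}s\,dk
\le\frac{t_0\sqrt{d/2}}{d^2(2\pi)^{d/2}\Gamma(\frac d2)}
\int_0^{t_0}(t_0-t)\,t^{\frac{d-3}2}dt
=\frac{2\sqrt2\ t_0^{(d+3)/2}}{d^{3/2}(d^2-1)(2\pi)^{d/2}\Gamma(\frac d2)}
\]
So the left hand side of (d), divided by $4r^3$, is at most
\[
(1-r)\,\frac{9\sqrt3\ d^{3/2}\ t_0^{d/2-1}}{(d^2-1)(2\pi)^{d/2}\Gamma(\frac d2)}
\]
We need this to be at most $0.81$. For $d=3$ it is a multiple of $(1-r)\sqrt r$,
which increases on $(0,\frac29]$, and its value at $r=\frac29$ is
$\frac{63}{8\pi^2}<0.8$. For $d\ge4$, replace $1-r$ by $1$ and $t_0$ by $2$. The
resulting expression decreases with $d$, and equals
$\frac{12\sqrt3}{5\pi^2}<0.43$ at $d=4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}\label{appNot}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
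\hline
Notation&Definition&Comments\\ \hline
$X,\ V$&introduction&torus and its volume\\ \hline
$\rho_X,\ \rho_X^0,\ \rho^0$&introduction&density and condensate densities\\ \hline
$\hat n(k)$&introduction&momentum distribution\\ \hline
$\eps,\ s,\ \xi,\ \cZ$&introduction&functions of momentum, zeros of $s$\\ \hline
$K,\ \bK$&\S\ref{secPos}&$H-\mu N$ for one copy and for two\\ \hline
$\gamma$&\S\ref{secPos}&$\ev{a_0^*a_e}$\\ \hline
$u_x,\ v_x$&\S\ref{secPos}&sum and difference modes\\ \hline
$[O],\ B(k,k')$&Definition \ref{defDuh}&Duhamel norms\\ \hline
$c_x,\ g,\ w,\ D$&Definition \ref{defTrial}&comparison operator and its data\\ \hline
$f,\ h$&Proposition \ref{propIR}&quantum and thermal parts of $g$\\ \hline
$m,\ r,\ \sigma$&\S\ref{secStrong}&$\rho=m+r$, \ $\sigma=r(1-r)$\\ \hline
$\gamma_\infty,\ \Delta$&Lemma \ref{lemLimit}&nearest neighbour data of $\omega$\\ \hline
$\nu,\ \nu_0$&\S\ref{secStrong}&limits of $g$ and $\rho_X^0$, divided by $m+1$\\ \hline
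\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{ALSSY}
M.~Aizenman, E.~H. Lieb, R.~Seiringer, J.~P. Solovej, and J.~Yngvason.
Bose--Einstein quantum phase transition in an optical lattice model.
{\em Phys. Rev. A}, 70:023612, 2004.

\bibitem{And}
P.~W. Anderson. Limits on the energy of the antiferromagnetic ground state.
{\em Phys. Rev.}, 83:1260, 1951.

\bibitem{Ov}
T.~Balaban, J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz.
Complex Bosonic Many--body Models: Overview of the Small Field Parabolic Flow.
Preprint, 2016.

\bibitem{P1}
T.~Balaban, J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz.
The Small Field Parabolic Flow for Bosonic Many--body Models: Part 1 --- Main
Results and Algebra. Preprint, 2016.

\bibitem{P2}
T.~Balaban, J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz.
The Small Field Parabolic Flow for Bosonic Many--body Models: Part 2 ---
Fluctuation Integral and Renormalization. Preprint, 2016.

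\bibitem{DLS}
F.~J. Dyson, E.~H. Lieb, and B.~Simon. Phase transitions in quantum spin systems
with isotropic and nonisotropic interactions. {\em J. Stat. Phys.}, 18:335--383, 1978.

\bibitem{FB}
H.~Falk and L.~W. Bruch. Susceptibility and fluctuation.
{\em Phys. Rev.}, 180:442--444, 1969.

\bibitem{FWGF}
M.~P.~A. Fisher, P.~B. Weichman, G.~Grinstein, and D.~S. Fisher. Boson localization
and the superfluid--insulator transition. {\em Phys. Rev. B}, 40:546--570, 1989.

\bibitem{FS}
J.~Fr\"ohlich and T.~Spencer. Massless phases and symmetry restoration in abelian
gauge theories and spin systems. {\em Commun. Math. Phys.}, 83:411--454, 1982.

\bibitem{GS}
C.~Garban and T.~Spencer. Continuous symmetry breaking along the Nishimori line.
arXiv:2109.01617.

\bibitem{Gin}
J.~Ginibre. General formulation of Griffiths' inequalities.
{\em Commun. Math. Phys.}, 16:310--328, 1970.

\bibitem{KT}
H.~Katsura and H.~Tasaki. Ground states of the spin-1 Bose--Hubbard model.
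{\em Phys. Rev. Lett.}, 110:130405, 2013.

\bibitem{KLS}
T.~Kennedy, E.~H. Lieb, and B.~S. Shastry. The XY model has long-range order for all
spins and all dimensions greater than one. {\em Phys. Rev. Lett.}, 61:2582--2584, 1988.

\bibitem{LM}
E.~H. Lieb and D.~Mattis. Ordering energy levels of interacting spin systems.
{\em J. Math. Phys.}, 3:749--751, 1962.

\bibitem{MM}
T.~Matsubara and H.~Matsuda. A lattice model of liquid helium, I.
{\em Prog. Theor. Phys.}, 16:569--582, 1956.

\bibitem{OA1}
OpenAI. Bose--Einstein condensation at positive temperature in the dilute
hard-sphere gas. Preprint, github.com/openai/math, 2026.

\bibitem{OA2}
OpenAI. Spontaneous magnetization in the quantum Heisenberg ferromagnet.
Preprint, github.com/openai/math, 2026.

\bibitem{PO}
O.~Penrose and L.~Onsager. Bose--Einstein condensation and liquid helium.
{\em Phys. Rev.}, 104:576--584, 1956.

\bibitem{Sim}
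B.~Simon. Universal diamagnetism of spinless Bose systems.
{\em Phys. Rev. Lett.}, 36:1083--1084, 1976.

\bibitem{Toth}
B.~T\'oth. Upper bound on the condensate in hard core Bose lattice gas.
mp\_arc 91-10, 1991.

\bibitem{Wat}
G.~N. Watson. Three triple integrals. {\em Quart. J. Math.}, 10:266--276, 1939.

\end{thebibliography}
\end{document}
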